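# Explicit Noether Normalizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A general linear change of coordinates puts a variety in affine $n$-space into Noether position. In characteristic zero, we construct a list of $\delta^{O(n)}$ integer matrices that contains such a change of coordinates for every variety cut out by equations of degree at most $\delta$. The earlier explicit bound was $\delta^{O(n^2)}$. The same method yields hitting sets for eliminants, regular values of polynomial maps, and resultant systems.

## 1. Introduction

Many algorithms in elimination theory start from a system
$$f_1(x)=f_2(x)=\cdots=f_s(x)=0 \tag{1.1}$$
of equations of degree at most $\delta$ in $n$ unknowns and ask for general coordinates. Throughout, $K$ is an algebraically closed field of characteristic zero and $\delta\ge2$. Let $X\subset K^n$ be the solution set of (1.1). An invertible matrix with rows $\ell_1,\dots,\ell_n$ *normalizes* $X$ if, for every irreducible component $Y$ of $X$, the map
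$$(\ell_1,\dots,\ell_e):Y\to K^e,\qquad e=\dim Y,$$
is finite. A random matrix has this property. Our aim is to write down, without looking at the equations, a short list of matrices that is certain to contain one.

Explicit lists of length $\delta^{O(n^2)}$ follow from Bézout's theorem, by choosing one row at a time; compare [DFGS]. Giusti and Heintz [GH] computed the dimension of $X$ in time $s^{O(1)}\delta^{O(n)}$. Their algorithm is non-uniform or randomized, because its general choices come from the correct test sequences of [HS], which are not explicit. Chistov [Ch] obtained a deterministic algorithm in characteristic zero, whose choices are computed from the given equations. This leaves the problem of finding one explicit list of length $\delta^{O(n)}$ for all systems (1.1).

Lists that are independent of the input are the subject of Mulmuley's program [Mu2] and of Guo's *variety evasive subspace families* [Gu]. The constructions of Guo, and of Andrews and Garg [AG], treat all varieties of a given degree. A list with that property cannot solve our problem: at the Bézout degree its length must be $\delta^{\Omega(n^2)}$ (Remark 4.5). The degrees of the equations have to be used in some other way.

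In Section 2 we use them to count the linear spaces spanned by the cones of a tropical variety. In Section 3 we show that this count survives elimination and passage to limits. This leads to Theorem 3.1, an explicit hitting set for all proper subvarieties obtained by these operations. In Section 4 we prove our main result.

**Theorem 1.1.** *Given $n$, $\delta$ and a rational number $0<\varepsilon<1$, one can compute in deterministic time $(\delta^n/\varepsilon)^{O(1)}$ a list of at most*
$$2^{O(n)}\,\delta^{3n+O(1)}\,\varepsilon^{-4}$$
*invertible integer $n\times n$ matrices with the following property. For every system (1.1) of degree at most $\delta$, with any number of equations, all but an $\varepsilon$-fraction of the list normalizes $X$.*

Each matrix is a fixed Vandermonde matrix times a diagonal matrix $\operatorname{diag}(\tau^{w_1},\dots,\tau^{w_n})$. For homogeneous systems, the kernels of the first $j$ rows form an evasive family in the sense of [Gu], for each $j$. The length is optimal up to a polynomial when $\delta\ge n^{1+c}$ for a fixed $c>0$. We make no claim of optimality for small $\delta$.

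## 2. Tropical Graphs

We give $K$ the trivial valuation. The tropicalization $\operatorname{trop}(W)\subset\mathbb R^m$ of a closed subvariety $W\subset(K^*)^m$ is a finite union of rational polyhedral cones. We shall need the following facts, for which we refer to [MS, Chapters 3 and 6].

* **(T1)** The valuation vector of any point of $W$ over the Puiseux series field $K\{\!\{\tau\}\!\}$ lies in $\operatorname{trop}(W)$. If $W$ is irreducible, then $\operatorname{trop}(W)$ is pure of dimension $\dim W$.
* **(T2)** If $\pi$ is a coordinate projection of tori, then $\operatorname{trop}(\overline{\pi(W)})=\pi(\operatorname{trop}(W))$.
* **(T3)** The extended tropicalization of the closure of $W$ in $K^m$ is the closure of $\operatorname{trop}(W)$ in $(\mathbb R\cup\{\infty\})^m$.
* **(T4)** Let $W$ be smooth, and choose a smooth projective compactification with simple normal crossing boundary. Attach to each boundary component the vector of orders of the $m$ coordinates along it. Then $\operatorname{trop}(W)$ is the union of the cones spanned by those sets of vectors whose components have a common point [HKT].

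Let $f_1,\dots,f_s$ be nonzero polynomials of degree at most $\delta$ in $k$ variables. Put $m=k+s$ and
$$(g_1,\dots,g_m)=(x_1,\dots,x_k,f_1,\dots,f_s).$$
These functions embed $U=\{g_1\cdots g_m\neq0\}\subset K^k$ as a closed subvariety of $(K^*)^m$.

**Theorem 2.1.** *The set $\operatorname{trop}(U)$ is a finite union of $k$-dimensional rational cones, which span at most $\binom{k+2s\delta}{k}$ distinct linear subspaces.*

**Example 2.2.** Let $s=1$. There is one cone for each vertex and one for each edge of the Newton polytope $Q$ of $f_1$. The doubles of the vertices and of the midpoints of the edges are distinct lattice points of $2Q$. So there are at most $\binom{k+2\delta}{k}$ cones. Equality holds for $f_1=1+x_1+\cdots+x_k$. ◇

In general, the role of the midpoints is played by special values of the logarithmic Gauss map. We separate these values by the standard technique of lifting sections from log canonical centers. It rests on the Kawamata–Viehweg vanishing theorem [La, §9.1.C]: *if $A$ is a nef and big $\mathbb Q$-divisor on a smooth projective variety $Y$, and its fractional part has simple normal crossing support, then $H^1(Y,K_Y+\lceil A\rceil)=0$.*

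*Proof of Theorem 2.1.* Choose a compactification $Y_0$ of $U$ as in (T4) that dominates $\mathbb P^k$. By purity, the $k$-dimensional cones in (T4) already cover $\operatorname{trop}(U)$. Let $\mathcal V$ be the set of their linear spans.

For each $k$-subset $I\subset[m]$ consider the form
$$\omega_I=\bigwedge_{i\in I}\frac{dg_i}{g_i}=G_I\,\frac{dx_1\wedge\cdots\wedge dx_k}{g_1\cdots g_m},\qquad G_I=\det\Big(\frac{\partial g_i}{\partial x_l}\Big)_{i\in I,\;l\in[k]}\prod_{j\notin I}g_j .$$
The polynomials $G_I$ have degree at most $s\delta$. They define the logarithmic Gauss map $\gamma=[\omega_I]_I$, a rational map to Plücker space.

Fix $V\in\mathcal V$. It comes from $k$ boundary components through a point $P\in Y_0$. Let $t_1,\dots,t_k$ be their local equations. Then $g_i=u_i\prod_l t_l^{a_{li}}$ with units $u_i$, and $V$ is the row space of the integer matrix $a=(a_{li})$, which has rank $k$. Hence
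$$\omega_I=(\det a_I+h_I)\,\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_k}{t_k},$$
where $h_I$ is regular and vanishes at $P$. So $\gamma$ is regular at $P$, and $\gamma(P)$ is the Plücker point $[V]$. Let $F_V$ be the exceptional divisor of the blow-up of $P$, or $P$ itself if $k=1$. Then
$$\gamma(F_V)=[V],\quad\text{and some }\omega_I\text{ has a pole of order exactly one along }F_V. \tag{2.1}$$
If $\gamma$ is constant, then $|\mathcal V|=1$ and we are done. Assume that it is not.

Let $S$ be the finite set of points $[V]$, and let $B$ be the reduced divisor $\mathbb P^k\setminus U$. Its degree is at most $k+s\delta+1$. By resolution of singularities, there is a birational morphism $\mu:Y\to\mathbb P^k$, with $Y$ smooth and projective, such that:

* every $F_V$ appears as a divisor on $Y$, and $\gamma$ is a morphism on $Y$;
* the ideal sheaf $\mathcal I_S$ generates an invertible ideal $\mathcal O_Y(-E)$;
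* the divisor $E+\mu^*B$ has simple normal crossing support.

Let $L$ be the pullback by $\gamma$ of a general hyperplane. Put $D=(\mu^*B)_{\rm red}$, and let $D'$ be the sum of the components of $D$ that lie in the support of $E$. Each $F_V$ is a component of $D'$.

For large $\nu$ the sheaf $\mathcal I_S(\nu)$ is globally generated, so $\nu L-E$ is nef. Choose a rational $\alpha\in(0,1/\nu]$ such that all coefficients of $\alpha E$ are less than $1$. Then choose a rational $\beta>0$ such that all coefficients of $\beta\mu^*B$ are less than $\alpha$. The divisor
$$A=(L-\alpha E)+\beta\mu^*B$$
is nef and big. In $-\alpha E+\beta\mu^*B$, the components of $E$ have coefficients in $(-1,0)$, and the other components of $D$ have coefficients in $(0,1)$. Thus $\lceil A\rceil=L+D-D'$. By the vanishing theorem, the restriction map
$$H^0(Y,K_Y+D+L)\longrightarrow H^0\big(D',(K_Y+D+L)|_{D'}\big) \tag{2.2}$$
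is surjective.

The divisor $D'$ is the disjoint union of its parts over the points of $S$. The target of (2.2) is therefore a direct sum indexed by $\mathcal V$. We claim that every summand is nonzero. The $g_i$ are units off $D$, so each $\omega_I$ is a global section of $K_Y+D$. Take $I$ as in (2.1), and multiply $\omega_I$ by the pullback of a linear form that is nonzero at $[V]$. The product does not vanish identically on $F_V$. This proves the claim, and hence
$$|\mathcal V|\le h^0(Y,K_Y+D+L).$$

Sections of a divisor on $Y$ inject into sections of its push-forward to $\mathbb P^k$. The push-forward of $K_Y+D+L$ has degree at most
$$-(k+1)+(k+s\delta+1)+s\delta=2s\delta .$$
The forms of this degree on $\mathbb P^k$ make up a space of dimension $\binom{k+2s\delta}{k}$. ∎

## 3. Points off an Eliminant

We consider two operations that turn a closed subset of $K^n$ into a closed subset of $K^{n-1}$. To *eliminate* a coordinate is to project along it and take the Zariski closure. To *specialize* a coordinate is to intersect with the hyperplane where it vanishes. An *$(N,\delta)$-eliminant* is any set obtained by a sequence of these operations from the zero set in $K^N$ of polynomials of degree at most $\delta$.

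The degree of an eliminant can be exponential in $N$. A list of points that lies on no hypersurface of such a degree needs $\delta^{\Omega(N^2)}$ members when the ambient dimension is proportional to $N$. Eliminants are much easier to avoid.

**Theorem 3.1.** *Given $n\le N$, $\delta$ and $\varepsilon$, one can compute in time $(\delta^N/\varepsilon)^{O(1)}$ a list of points in $\mathbb Z^n$ such that every $(N,\delta)$-eliminant $X\subsetneq K^n$ contains at most an $\varepsilon$-fraction of the list.*

The proof takes four lemmas. We first isolate the property that Theorem 2.1 provides. For $J\subset[n]$, let $O_J\subset K^n$ be the torus of points with support $J$, and let $\pi_J$ be the projection onto the coordinates in $J$.

The *degree* of a closed set is the sum of the degrees of all its irreducible components. It does not increase under either operation, and a closed set of degree at most $d$ is cut out by polynomials of degree at most $d$; see [He].

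**Definition 3.2.** A closed set $X\subset K^n$ has *type $(\kappa,d)$* if $\deg X\le d$ and there is a set $\mathcal V$ of at most $\kappa$ linear subspaces of $\mathbb R^n$ with the following property. For every $J$, the set $\operatorname{trop}(X\cap O_J)$ is a finite union of rational cones, each of which spans $\pi_J(V)$ for some $V\in\mathcal V$.

**Lemma 3.3.** *Let $W\subset O_I$ be closed, and write $\operatorname{trop}(W)$ as a finite union of rational cones $\sigma$. For $J\subset I$, the set $\operatorname{trop}(\overline W\cap O_J)$ is the union of some of the cones $\pi_J(\sigma)$.*

*Proof.* We may assume $J\ne I$. By (T3), we must find the limits of sequences $u$ in $\sigma$ such that $u_J$ converges and $u_i\to\infty$ for $i\in I\setminus J$. Every such limit lies in the closed cone $\pi_J(\sigma)$.

Suppose that one such sequence exists. Then $\min_{i\in I\setminus J}u_i$ is unbounded above on a polyhedron $\sigma\cap\{\|u_J\|_\infty\le c\}$. By linear programming, its recession cone contains a vector $v\in\sigma$ with $v_J=0$ and $v_i>0$ for $i\in I\setminus J$. For any $u\in\sigma$, the points $u+\lambda v$ converge to $(u_J,\infty)$ as $\lambda\to\infty$. So all of $\pi_J(\sigma)$ is attained. ∎

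**Lemma 3.4.**
1. *Elimination and specialization preserve the type $(\kappa,d)$.*
2. *The graph of a polynomial map $K^k\to K^s$ of degree at most $\delta$ has type $\big(\binom{k+2s\delta}{k},\delta^k\big)$.*
3. *Every $(N,\delta)$-eliminant has type $\big((10\delta)^N,\delta^N\big)$.*

*Proof.* In (1) we replace each $V\in\mathcal V$ by its projection. Specialization merely discards some of the tori $O_J$. If $\pi$ forgets the coordinate $i$, then $\overline{\pi(X)}$ is the union of the closures of the sets $\pi(X\cap O_I)$. Apply (T2) to the closure of each such set in $O_{I\setminus\{i\}}$, and then Lemma 3.3 to its closure in affine space. Both steps replace cones by coordinate projections, and projection commutes with taking linear spans.

In (2) we may discard the components of the map that are identically zero. The graph is then the closure of the variety $U$ of Section 2, so Theorem 2.1 and Lemma 3.3 apply. Cutting the graph with $k$ general hyperplanes gives $k$ equations of degree at most $\delta$ on $K^k$. Hence its degree is at most $\delta^k$.

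For (3), recall that the zero set of any collection of polynomials on $K^N$ is cut out by $N+1$ general linear combinations of them. It is therefore obtained by specialization from the graph of a map $K^N\to K^{N+1}$. It remains to check that
$$\binom{N+2(N+1)\delta}{N}\le(10\delta)^N .$$
This is clear for $N=1$. For $N\ge2$ the left side is at most $(2.72\,(1+3\delta))^N$, and $\delta\ge2$. ∎

**Lemma 3.5.** *If $X\subsetneq K^n$ has type $(\kappa,d)$, then $\operatorname{trop}(X\cap(K^*)^n)$ is covered by at most $\kappa$ hyperplanes $a^\perp$ with $0\neq a\in\mathbb Z^n$ and $\|a\|_\infty\le d$.*

*Proof.* Some nonzero polynomial $h$ of degree at most $d$ vanishes on $X$. The tropicalization is covered by the hyperplanes $a^\perp$, where $a$ is the difference of two distinct exponent vectors of $h$. A convex cone inside a finite union of hyperplanes lies in one of them, and so does its span. We keep one hyperplane for each span. ∎

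We now define the list. We reduce the Kronecker substitution modulo primes, as in identity tests for sparse polynomials [KS]. Given $n,\kappa,d$ and $\varepsilon$, put
$$R=\big\lceil 2\kappa n\lceil\log_2(d+1)\rceil/\varepsilon\big\rceil,\qquad T=\lceil 2n^2d\,p_R/\varepsilon\rceil,$$
where $p_1<\dots<p_R$ are the first $R$ primes. For a prime $p$, define $w(p)\in\{0,\dots,p-1\}^n$ by
$$w_i(p)\equiv(d+1)^{i-1}\pmod p .$$
Let $\mathcal H(n,\kappa,d,\varepsilon)$ be the list, with repetitions, of the $RT$ points
$$\tau^{w(p)}=(\tau^{w_1(p)},\dots,\tau^{w_n(p)}),\qquad p\in\{p_1,\dots,p_R\},\quad \tau\in\{1,\dots,T\}. \tag{3.1}$$
Its length is $O(n^2dR^2\log R/\varepsilon)$. It can be written down in time $(n\kappa d/\varepsilon)^{O(1)}$.

Let $a$ be a nonzero integer vector with $\|a\|_\infty\le d$. The integer $\sum_i a_i(d+1)^{i-1}$ is nonzero, and its absolute value is less than $(d+1)^n$. It has at most $n\log_2(d+1)$ prime factors, and $a\cdot w(p)=0$ forces $p$ to be one of them. Consequently:

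> **(3.2)** Given at most $\kappa$ such vectors $a$, all but an $\varepsilon/2$-fraction of the primes $p_1,\dots,p_R$ satisfy $a\cdot w(p)\ne0$ for every $a$.

**Lemma 3.6.** *A set $X\subsetneq K^n$ of type $(\kappa,d)$ contains at most an $\varepsilon$-fraction of $\mathcal H(n,\kappa,d,\varepsilon)$.*

*Proof.* Apply (3.2) to the vectors of Lemma 3.5, and fix a prime $p$ that is not excluded. By (T1), the point $\tau^{w(p)}$ over $K\{\!\{\tau\}\!\}$ is not on $X$. Hence $h(\tau^{w(p)})\neq0$ for some equation $h$ of $X$ of degree at most $d$. This polynomial in $\tau$ has at most $dp\le\varepsilon T/2$ roots. ∎

*Proof of Theorem 3.1.* Take $\mathcal H(n,(10\delta)^N,\delta^N,\varepsilon)$ and apply Lemmas 3.4 and 3.6. ∎

**Example 3.7.** Let $n=3$, $d=2$ and $X=\{x_1x_2=x_3\}$. The only normal vector needed is $a=(1,1,-1)$, and $1+3-9=-5$. For $p=5$ we get the curve $(\tau,\tau^3,\tau^4)$, which lies on $X$. For every other prime, the point (3.1) lies on $X$ only when $\tau=1$. ◇

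Here is an explicit form of Sard's theorem.

**Corollary 3.8.** *One can compute in time $\delta^{O(k+n)}$ a list of points in $\mathbb Z^n$ that contains a regular value of every polynomial map $f:K^k\to K^n$ of degree at most $\delta$.*

*Proof.* The closure of the set of critical values is a proper subset of $K^n$, because $K$ has characteristic zero. It is obtained by eliminating $x\in K^k$ and $\lambda,u\in K^n$ from
$$y=f(x),\qquad \sum_i\lambda_i\nabla f_i(x)=0,\qquad \lambda\cdot u=1 .$$
So it is a $(k+3n,\delta)$-eliminant. ∎

For $k<n$, a regular value is a point outside the image of $f$. This special case is closely related to the elusive functions of Raz [Ra]. See [GMOW, Na] for earlier work on elusive curves.

## 4. A Short List of Coordinate Systems Suffices

We now pass from points to matrices. Let $M$ be the Vandermonde matrix $(j^{\,i-1})_{1\le i,j\le n}$. For $t\in K^n$ put
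$$M(t)=M\cdot\operatorname{diag}(t_1,\dots,t_n),$$
and let $M_e(t)$ consist of its first $e$ rows. Any $e$ columns of the first $e$ rows of $M$ are independent. Matrices of this kind are used as rank condensers for linear spaces in [GR]. Their effect on other varieties is governed by the torus degenerations of Chow forms studied in [KSZ].

By an *algebraic cone* we mean a closed subset of $K^n$ that is stable under scaling. If such a cone is irreducible, of dimension $e\ge1$ and degree $d$, then its *Chow form* is a polynomial in $e$ linear forms, of degree $d$ in each. It vanishes exactly when these forms have a common nonzero root on the cone.

**Proposition 4.1.** *Let $\mathcal E\subset\{1,\dots,n-1\}$. For $e\in\mathcal E$, let $C_e\subset K^n$ be an algebraic cone of type $(\kappa,d)$ and dimension at most $e$. Suppose that*
$$\kappa'\ge\kappa\sum_{e\in\mathcal E}\binom{n}{e+1}.$$
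*Then all but an $\varepsilon$-fraction of the points $t\in\mathcal H(n,\kappa',d,\varepsilon)$ satisfy $C_e\cap\ker M_e(t)\subset\{0\}$ for every $e\in\mathcal E$.*

*Proof.* For $e\in\mathcal E$ and $|I|=e+1$, the set $C_{e,I}=\overline{\pi_I(C_e)}$ is a proper subset of $K^I$ of type $(\kappa,d)$. Lemma 3.5 attaches at most $\kappa$ vectors to it, and we pad these with zeros. This gives at most $\kappa'$ vectors in all. By (3.2), after discarding an $\varepsilon/2$-fraction of the primes, we may assume that $w=w(p)$ is orthogonal to none of them.

We claim that $C_e\cap\ker M_e(\tau^w)$ has no nonzero point $x$ over $K\{\!\{\tau\}\!\}$. Suppose that it does, and scale $x$ so that the least valuation of the entries $\tau^{w_j}x_j$ is zero. Their residues form a nonzero vector killed by the first $e$ rows of $M$. At least $e+1$ of these residues are nonzero. Let $I$ be a set of $e+1$ such indices. Then $\pi_I(x)$ is a point of $C_{e,I}$ with valuation vector $-w_I$. By (T1), this contradicts the choice of $w$.

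Call $\tau_0\in K$ *bad* for $e$ if $\ker M_e(\tau_0^w)$ meets $C_e\setminus\{0\}$. The bad values form a closed set, because the projectivization of $C_e$ is complete. By the claim, this set is finite. Fix a value $\tau_1$ outside it.

Let $C$ be a component of $C_e$ of dimension $e'\ge1$. For a general $e'\times e$ matrix $Q$, the rows of $QM_e(\tau_1^w)$ have no common nonzero root on $C$. The Chow form of $C$, evaluated at $QM_e(\tau^w)$, is thus a nonzero polynomial in $\tau$ of degree at most $e'p\deg C$. It vanishes whenever $\ker M_e(\tau^w)$ meets $C\setminus\{0\}$.

Summing over the components and over $e$, we find at most $n^2dp\le\varepsilon T/2$ bad values. ∎

We shall apply this to the directions at infinity of the components of $X$. A component of small dimension need not be cut out by equations of low degree. We reach it as a limit, and this is why specialization was allowed in Section 3.

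**Lemma 4.2.** *Let $X\subset K^n$ be defined by equations of degree at most $\delta$, and let $1\le e\le n-1$. There is an algebraic cone $C_e\subset K^n$ of dimension at most $e$ which is an $(n+4,\delta)$-eliminant and contains the directions at infinity of all $e$-dimensional components of $X$.*

*Proof.* If there are no such components, take $C_e=\{0\}$. Otherwise, homogenize every equation to degree $\delta$ with a new variable $x_0$. This defines a set $\widehat X\subset K^{n+1}$. For each $e$-dimensional component $Y$ of $X$, the cone $\widehat Y$ over its projective closure is a component of $\widehat X$ of dimension $e+1$.

Let $f=(f_1,\dots,f_{n-e})$ consist of general linear combinations of the homogenized equations. Outside $\widehat X$, the set $f^{-1}(0)$ has dimension at most $e+1$. Hence each $\widehat Y$ is a component of $f^{-1}(0)$. It follows that $f:K^{n+1}\to K^{n-e}$ is dominant. Choose $b\ne0$ such that $f^{-1}(b)$ has dimension $e+1$. By homogeneity, so does $f^{-1}(zb)$ for every $z\neq0$. Therefore
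$$Z=\{(x_0,x,v,z,u)\in K^{n+4}:\ f(x_0,x)=zb,\ \ vx_0=1,\ \ uz=1\}$$
has dimension at most $e+2$.

First eliminate $u$. The resulting set $W$ has no component inside $\{z=0\}$. Specializing $z$ thus gives a set $W_0$ of dimension at most $e+1$.

We check that $W_0$ contains the lift $\{(y,1/y_0):y\in\widehat Y,\ y_0\neq0\}$. Every component of $\{f=zb,\ vx_0=1\}\subset K^{n+3}$ has dimension at least $e+2$. At a general point of the lift, the intersection of this set with $\{z=0\}$ has dimension $e+1$. A component through that point is therefore not contained in $\{z=0\}$, so it lies in $W$. Since $W_0$ is closed, it contains the whole lift.

Next eliminate $v$. We obtain a set of dimension at most $e+1$ that contains every $\widehat Y$ and has no component inside $\{x_0=0\}$. Finally specialize $x_0$, and call the result $C_e$. It has dimension at most $e$, and it contains every $\widehat Y\cap\{x_0=0\}$. All four steps respect the action of $K^*$ with weights $(1,1,-1,\delta,-\delta)$ on $(x_0,x,v,z,u)$. So $C_e$ is an algebraic cone. ∎

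*Proof of Theorem 1.1.* The list consists of the matrices
$$M(t),\qquad t\in\mathcal H\big(n,\ 2^n(10\delta)^{n+4},\ \delta^{n+4},\ \varepsilon\big).$$
They are invertible. The bounds on length and time follow from the estimates after (3.1).

Given $X$, apply Proposition 4.1 to the cones of Lemma 4.2, whose type is given by Lemma 3.4. For all but an $\varepsilon$-fraction of the list, and for all $1\le e\le n-1$, the rows $\ell_1,\dots,\ell_e$ have no common nonzero root on $C_e$.

Fix such a matrix and a component $Y$ of dimension $e$ in this range. The forms $x_0,\ell_1,\dots,\ell_e$ have no common zero on the projective closure $\overline Y$. They define a finite morphism $\overline Y\to\mathbb P^e$, and the preimage of $K^e$ is $Y$. Hence $Y\to K^e$ is finite. The cases $e=0$ and $e=n$ are trivial. ∎

For projective varieties, this gives a uniform and parallel algorithm for the problem of [GH]. It uses only field operations and equality tests.

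**Corollary 4.3.** *Let $f_1,\dots,f_s$ be forms of positive degree at most $\delta$ in $n$ variables, over any field of characteristic zero. The dimension of their zero set, and a linear system of parameters on it, can be computed by a uniform deterministic algorithm with $s^{O(1)}\delta^{O(n)}$ operations, in parallel arithmetic time $(n\log(s\delta))^{O(1)}$.*

*Proof.* Take the list of Theorem 1.1 with $\varepsilon=1/2$. For each matrix and each $j$, test whether $f_1,\dots,f_s,\ell_1,\dots,\ell_j$ have only the trivial common zero. By Macaulay's bound, this holds if and only if they generate all forms of degree $n(\delta-1)+1$. That is a rank condition on a matrix of size $s\delta^{O(n)}$, and it can be tested in parallel [Mu1].

Let $e$ be the dimension of the zero set in $K^n$. Every test with $j<e$ fails, and a normalizing matrix passes the test with $j=e$. ∎

Our last application concerns the classical resultant $\operatorname{Res}$ of $n$ forms in $n$ variables.

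**Corollary 4.4.** *Let $s>n$. In time $(s\delta/n)^{O(n)}$ one can list integer $n\times s$ matrices $\Lambda$ with the following property. A vector $f$ of $s$ forms of degree $\delta$ in $n$ variables has a nontrivial zero if and only if $\operatorname{Res}(\Lambda f)=0$ for every $\Lambda$ in the list.*

*Proof.* A zero of $f$ is a zero of every $\Lambda f$. Conversely, suppose that $f$ has no nontrivial zero. The closure $C\subset K^s$ of its image is an algebraic cone of dimension at most $n$. By Lemma 3.4 it has type $\big(\binom{n+2s\delta}{n},\delta^n\big)$. Apply Proposition 4.1 in $K^s$, with $\mathcal E=\{n\}$ and $\varepsilon=1/2$. It supplies a list of the stated size in which some $\Lambda=M_n(t)$ satisfies $C\cap\ker\Lambda=\{0\}$. For this matrix, $\Lambda f(x)=0$ implies $f(x)=0$, and hence $x=0$. ∎

Doğan, Tsigaridas and Zafeirakopoulos [DTZ] proved that $\binom{\delta+n-1}{n-1}s-n^2+1$ suitable matrices suffice, and they asked for an explicit choice. Corollary 4.4 does not reach that number. It is within a polynomial of it when $\delta\ge n^{1+c}$ and $s\le\delta^{O(1)}$.

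**Remark 4.5.** Interpolation gives the lower bounds quoted in the introduction; sharper ones are in [Gu]. Let $1\le e<n$, and fix a subspace of $K^n$ of dimension $e+1$. The kernel of the first $e$ rows of any matrix contains a line in this subspace. If a list has fewer than $\binom{d+e}{e}$ members, some nonzero form of degree $d$ on the subspace vanishes on all these lines. No member of the list normalizes its zero set.

For $e=n-1$ and $d=\delta$, the list in Theorem 1.1 therefore needs at least $(\delta/n)^{n-1}$ members. This is $\delta^{\Omega(n)}$ when $\delta\ge n^{1+c}$. For $e=\lfloor n/2\rfloor$ and $d=\delta^{n-e}$, a list that serves all varieties of at most the Bézout degree needs $\delta^{\Omega(n^2)}$ members.

Characteristic zero is essential to our proof of Theorem 2.1. It is needed for resolution and vanishing, and also to recover the subspace $V$ from the value of the Gauss map. We do not know whether Theorem 1.1 has an analogue in small positive characteristic.
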